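\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Collisions of poles and rates of blowup of complex-valued solutions of the modified KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\sech{\mathop{\rm sech}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}

\begin{document}
\maketitle

\noindent{\bf Abstract.}\, The finite-time singularities of all complex-valued $H^\infty(\R)$ solutions of
$$
u_t+6u^2u_x+u_{xxx}=0
$$
are described. Blowup takes place at finitely many points. At each of them a square number of poles meet, in the pattern of a rational solution of the second Painlev\'e equation. Either $\|u(t)\|_\infty\sim C(T-t)^{-\nu}$ with $\nu\in\{1,\frac53,2,\frac73,\frac83,3,\dots\}$, or the growth is faster than every power. Each of these exponents is attained by an exponentially decaying solution, and arbitrarily fast blowup also occurs.

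\section{Introduction}

This paper concerns the way in which smooth, complex-valued solutions of the modified Korteweg--de Vries equation
\begin{equation}\label{mkdv}
u_t+6u^2u_x+u_{xxx}=0,\qquad x\in\R,
\end{equation}
lose their regularity. Real-valued solutions in $H^\infty=\bigcap_jH^j(\R)$ are global. Bona, Vento and Weissler \cite{BVW} showed that complex-valued ones need not be. They followed the poles of the two-soliton solutions in the complex $x$-plane, and obtained blowup by restricting to a horizontal line which a pole crosses. They also found that, for exceptional amplitudes, four poles collide. Three of them obey the law $(x-a)^3\sim-12t$, while the fourth arrives at finite speed \cite[Theorem 5.1]{BVW}. One of their aims was to learn in what ways a singularity can be produced.

Explicit singular solutions of the complex KdV equation appear in \cite{Bir,BW,Li,SYZ}. For \eqref{mkdv}, Alejo and Mu\~noz \cite{AlMu} proved that complex solitons are stable away from their blowup times, and continued nearby solutions past those times. Collisions of a triangular number of poles are known for rational and elliptic solutions of KdV \cite{AMM,AM,DS}, and for singular solitons \cite{GN}; see also \cite{SW}. Their relation with the second Painlev\'e equation is studied by formal asymptotics in \cite{Mc}. These works do not determine the possible rates of blowup of a general solution.

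Here an arbitrary solution $u\in C([0,T);H^\infty)$ which blows up at time $T$ is considered. No weighted decay, analyticity or spectral condition is assumed. We prove in Theorem \ref{main} that there are finitely many singular points. Near each such point $a$, the solution is a smooth function plus $n^2$ simple poles, for some integer $n\ne0$, and
$$
u(x,T)=\frac{in}{x-a}+\text{smooth}.
$$
The poles approach $a$ like $(T-t)^{1/3}$ times the roots of two consecutive Yablonskii--Vorob'ev polynomials. The collision found in \cite{BVW} is the case $|n|=2$.

Although the collision is self-similar, the growth of the solution never has the self-similar rate $(T-t)^{-1/3}$. Either
\begin{equation}\label{rate}
\|u(t)\|_\infty\sim C(T-t)^{-\nu},\qquad
\nu\in\mathcal N:=\{1\}\cup\Big\{\frac j3:\ j=5,6,7,\dots\Big\},
\end{equation}
with $C>0$, or the norm grows faster than every power of $(T-t)^{-1}$. In particular $\|u(t)\|_\infty\ge c/(T-t)$ near $T$, and the exponent $4/3$ is impossible.

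This description is sharp. Any finite set of points and integers $n\neq0$ can be prescribed (Theorem \ref{profile}). Every $\nu\in\mathcal N$ is attained by a complex multi-soliton solution (Theorem \ref{allrates}). There is no upper bound on the speed of blowup (Theorem \ref{fast}). Finally, smoothness is needed, since \eqref{rate} fails in every Sobolev space of finite order (Remark \ref{rough}).

The argument starts from a determinant formula for $u$ relative to a small solution. Its derivation follows the method of spectral mappings \cite{Yu}, and related formulas for real solutions of KdV are found in \cite{GR,Ry}. The removal of poles by Darboux transformations, used in Section \ref{constr}, goes back to \cite{DG}.

\section{The Miura transformation and the rational solutions}\label{prelim}

It is convenient to write $u=iw$, so that
\begin{equation}\label{weq}
w_t-6w^2w_x+w_{xxx}=0.
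\end{equation}
The functions $q_0=w^2+w_x$ and $q_1=w^2-w_x$ then solve
\begin{equation}\label{kdv}
q_t-6qq_x+q_{xxx}=0,
\end{equation}
which is the compatibility condition for
\begin{equation}\label{lax}
\psi_{xx}=(q+k^2)\psi,\qquad \psi_t=(2q-4k^2)\psi_x-q_x\psi .
\end{equation}
The letter $v$ will denote a smooth solution of \eqref{weq}, with $p_0=v^2+v_x$ and $p_1=v^2-v_x$. All our singular solutions will have the form
\begin{equation}\label{rep}
w=v+\partial_x\log\frac{D_1}{D_0},\qquad q_j=p_j-2\partial_x^2\log D_j\quad(j=0,1),
\end{equation}
with $D_0$ and $D_1$ smooth.

Three groups of known facts will be used. The first is the local theory of Kenig, Ponce and Vega \cite{KPV}, whose contraction argument applies to complex data. Data in $H^\infty$ give a unique maximal solution in $H^\infty$, which continues as long as its $H^1$ norm is bounded. On any given bounded time interval, data $v_0$ which are small in $H^1$ give a solution with
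\begin{equation}\label{kpv}
\|v\|_{L^4_xL^\infty_t}\le C\|v_0\|_{H^1},\qquad \|v\|_{L^\infty_tH^j}\le C_j\|v_0\|_{H^j}\quad (j\ge1).
\end{equation}
Moreover, solutions of $V_t+V_{xxx}=G$ satisfy
\begin{equation}\label{kato}
\|V\|_{L^\infty_tL^2_x}+\|V_x\|_{L^\infty_xL^2_t}\le C\big(\|V(\cdot,0)\|_{L^2}+\|G\|_{L^1_tL^2_x}\big).
\end{equation}

The second concerns the rational solutions. Write $e^{kx-4k^3t}=\sum h_j(x,t)k^j$. For $m\ge1$, let $Q_m$ be the Wronskian of $h_1,h_3,\dots,h_{2m-1}$, normalized to be monic in $x$. Put $Q_0=1$ and $Q_{-m-1}=Q_m$. Thus
$$
Q_1=x,\qquad Q_2=x^3+12t,\qquad Q_3=x^6+60x^3t-720t^2 .
$$
Give $x^it^j$ the \emph{weight} $i+3j$. Then $Q_m$ has rational coefficients and is homogeneous of weight $m(m+1)/2$. By \cite{AM}, the function $q^{(m)}=-2\partial_x^2\log Q_m$ solves \eqref{kdv}, and $W_n=\partial_x\log(Q_n/Q_{n-1})$ satisfies
\begin{equation}\label{Wn}
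W_n^2=-\partial_x^2\log(Q_nQ_{n-1}).
\end{equation}
Up to scaling, the $Q_m(y,1)$ are the Yablonskii--Vorob'ev polynomials and the $W_n(y,1)$ are the rational solutions of the second Painlev\'e equation. The $n^2$ roots of $Q_n(y,1)Q_{n-1}(y,1)$ are simple \cite{FOU}. Denote their set by $Z_n$.

For $n\ne0$, the set $Z_n$ contains a real number. Otherwise \eqref{Wn} could be integrated over $\R$ at $t=1$, and the real function $W_n(\cdot,1)$ would vanish identically. By homogeneity, $0\in Z_n$ if $3\nmid n$.

The third fact is due to Duistermaat and Gr\"unbaum \cite[Proposition 3.3]{DG}. It involves only finitely many coefficients, and so holds for formal series.

\begin{lemma}\label{DG}
Let $q=m(m+1)x^{-2}+\sum_{j\ge-1}c_jx^j$ with $m\ge1$ an integer. If $\psi_{xx}=(q+k^2)\psi$ has a formal Laurent solution with a pole for infinitely many $k$, then $c_{-1}=c_1=\dots=c_{2m-1}=0$. Conversely, if these coefficients vanish, there are formal solutions $x^{-m}(1+\cdots)$ and $x^{m+1}(1+\cdots)$ for every $k$.
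\end{lemma}

\begin{definition}\label{adm}
A function $f$ has an {\rm admissible pole of charge} $n\in\mathbb Z\setminus\{0\}$ at $a$ if $f-n/(x-a)$ is smooth near $a$, and its Taylor series $\sum w_j(x-a)^j$ satisfies $w_0=w_2=\dots=w_{2|n|-2}=0$.
\end{definition}

If $w_{2j}$ is the first nonzero even coefficient, the odd part of $f^2-f'$ begins with $2(n-j)w_{2j}(x-a)^{2j-1}$. Hence, for $n>0$, admissibility says exactly that $f^2-f'$ satisfies the condition of Lemma \ref{DG} with $m=n$. The case $n<0$ is obtained by changing the sign of $f$.

\section{A determinant formula valid up to the blowup time}

\begin{proposition}\label{det}
Let $w\in C([0,T);H^\infty)$ solve \eqref{weq}, with $T<\infty$. There are a solution $v\in C([-2T,2T];H^\infty)$ and smooth functions $D_0,D_1$ on $\R\times[-2T,2T]$ with the following properties.
\begin{enumerate}
\item For $0\le t<T$, the $D_j$ do not vanish and \eqref{rep} holds.
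\item As $x\to+\infty$, $D_j-1$ and all its derivatives decay faster than any power of $x$, uniformly in $t$.
\item The zeros of $D_j(\cdot,T)$ have finite order.
\end{enumerate}
The corresponding statement holds for solutions on $(-T,0]$.
\end{proposition}

The proof requires solutions of \eqref{lax} for $k$ close to the imaginary axis. Write $\sigma=\Re k$ and $\Omega_A=\{k:\ |k|^2\sigma\ge A\}$. On the boundary of $\Omega_A$ one has $|\Re k^3|\le3A$, which is why both directions of time can be treated.

\begin{lemma}\label{weyl}
Let $q$ range over a bounded subset of $H^\infty$. For large $k\in\Omega_1$, the equation $\psi_{xx}=(q+k^2)\psi$ has solutions $\psi^\pm$, unique up to constant factors, such that $(\psi^\pm,\psi^\pm_x)\to0$ as $x\to\pm\infty$. They do not vanish, and $M_q^\pm=\psi_x^\pm/\psi^\pm$ is holomorphic in $k$. Uniformly in $x$ and $q$,
\begin{equation}\label{wkb}
M_q^\pm\sim\mp k+\sum_{j\ge1}\alpha_j(\mp k)^{-j},\qquad \alpha_1=\frac q2,\quad\alpha_2=-\frac{q_x}4,
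\end{equation}
where the $\alpha_j$ are polynomials in $q$ and its derivatives. Moreover, $|\psi^+(y)|\le Ce^{-\sigma(y-x)/4}|\psi^+(x)|$ for $y\ge x$.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $\psi^+$. The series \eqref{wkb} is the formal solution of $M_x+M^2=q+k^2$. Let $\widetilde M$ be its truncation at $j=N\ge5$. The error $R=q+k^2-\widetilde M_x-\widetilde M^2$ is $O(|k|^{-N})$, and $\|\widetilde M+k\|_{L^2}\le C/|k|$. Since $|k|^2\sigma\ge1$,
$$
\Re\int_x^y\widetilde M\le-\sigma(y-x)+\frac C{|k|}(y-x)^{1/2}\le-\frac\sigma2(y-x)+C'.
$$
The function $M=\widetilde M+h$ solves the Riccati equation if
$$
h(x)=-\int_x^\infty\exp\Big(2\int_x^y\widetilde M\Big)\big(R-h^2\big)(y)\,dy .
$$
The integral operator has norm at most $C/\sigma\le C|k|^2$ on $L^\infty$. For large $k$, the contraction principle gives a solution $h=O(|k|^{2-N})$, holomorphic in $k$. In particular $|h|\le\sigma/4$, so $\psi^+=\exp\int M$ has the stated decay. Two decaying solutions have zero Wronskian. Hence $M$ does not depend on $N$, and \eqref{wkb} follows.
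\end{proof}

\begin{proof}[Proof of Proposition \ref{det}]
Take for $v(\cdot,0)$ a smooth cutoff of $w(\cdot,0)$ to a far right half-line. It is small in $H^1$, so $v$ exists for $|t|\le2T$. After a translation, $v(x,0)=w(x,0)$ for $x\ge-1$. Fix $j$ and write $q=q_j$, $p=p_j$. Choose $A>1$ so large that Lemma \ref{weyl} applies on $\Omega_A$, with $M^+\ne M^-$, to $q(\cdot,0)$ and to every $p(\cdot,t)$. Let $\Gamma=\partial\Omega_A$, oriented upward, and put $[f,g]=fg_x-f_xg$.

\emph{Step 1: the two families of solutions.} Let $\psi_k^\pm$ and $\phi_k^\pm$ solve both equations \eqref{lax}, for $q$ and $p$ respectively, and decay at $\pm\infty$ when $t=0$. Normalize them by
$$
\psi_k^+(0,0)=\phi_k^+(0,0)=1,\qquad[\psi_k^+,\psi_k^-]=[\phi_k^+,\phi_k^-]=1 .
$$
The Wronskians do not depend on $(x,t)$. The decay persists in time, because $(\psi,\psi_x)$ solves a linear system in $t$ whose coefficients are bounded uniformly in $x$. Thus \eqref{wkb} applies at each time for large $k$, and \eqref{lax} gives $\partial_t\log\psi_k^+=4k^3+O(1/k)$. The same holds for $\phi_k^+$. Consequently, locally uniformly in $(x,t)$ with $0\le t<T$,
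\begin{equation}\label{asy}
\frac{\psi_k^+}{\phi_k^+}=1+O(1/k),\qquad \psi_k^+\psi_k^-,\ \phi_k^+\phi_k^-=\frac1{2k}\big(1+O(1/k)\big)
\end{equation}
as $k\to\infty$ in $\Omega_A$.

From now on the superscript $+$ is omitted. Since $\Re k^3$ is bounded on $\Gamma$, the functions $\psi_k$ and $\phi_k$ are bounded for $k\in\Gamma$, locally uniformly in $(x,t)$. By Lemma \ref{weyl} and \eqref{lax}, every derivative in $(x,t)$ satisfies
\begin{equation}\label{bound}
|\partial^\beta\phi_k|\le C_{\beta,L}|k|^{C_\beta}e^{-\sigma x/4},\qquad k\in\Gamma,\quad x\ge-L,\quad|t|\le2T .
\end{equation}

At the origin, $\psi_k$ and $\phi_k$ have the same Cauchy data. So do $\psi_k^-$ and $\phi_k^-+\rho(k)\phi_k$, where
$$
\rho=\frac1{M_q^--M_q^+}-\frac1{M_p^--M_p^+}\qquad\text{at }(x,t)=(0,0).
$$
As $p(\cdot,0)=q(\cdot,0)$ near $0$, the expansions \eqref{wkb} agree there. Hence $\rho$ decays faster than any power of $k$.

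\emph{Step 2: an integral equation.} Fix $(x,t)$ with $0\le t<T$, and $k$ in the interior of $\Omega_A$. For $l\in\Omega_A$, put
$$
F(l)=\psi_l[\phi_k,\phi_l^-]-\psi_l^-[\phi_k,\phi_l],\qquad
\widetilde F(l)=F(l)+\rho(l)\psi_l[\phi_k,\phi_l].
$$
Then $F(k)=\psi_k$, and $F(l)=\phi_k+O(1/l)$ by \eqref{wkb} and \eqref{asy}. Cauchy's formula gives
$$
\frac1{2\pi i}\int_\Gamma\big(F(l)-\phi_k\big)\frac{2l\,dl}{l^2-k^2}=\phi_k-\psi_k .
$$

The function $\widetilde F$ is built from the two bases $(\psi_l,\psi_l^-)$ and $(\phi_l,\phi_l^-+\rho\phi_l)$. It is unchanged if the same unimodular matrix is applied to both. They may therefore be replaced by the bases whose Cauchy data at the origin form the identity matrix. It follows that $\widetilde F$ is an even entire function of finite order. It is bounded on $\pm\Gamma$, and hence between these curves by the Phragm\'en--Lindel\"of principle. So the above integral, with $\widetilde F$ in place of $F$, can be moved to the imaginary axis, where it vanishes by symmetry.

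Subtract the two integrals and use $[\phi_k,\phi_l]=(k^2-l^2)\int_x^\infty\phi_k\phi_l$. The result is
\begin{equation}\label{glm}
\psi_k+\int_\Gamma\Big(\int_x^\infty\phi_k\phi_l\,dy\Big)\psi_l\,d\mu(l)=\phi_k,\qquad d\mu=\frac{l\rho(l)}{\pi i}\,dl .
\end{equation}
By continuity this holds for $k\in\Gamma$ as well.

\emph{Step 3: the determinant.} Let $\mathcal H=L^2(\Gamma,|\mu|)$, with the bilinear form $(f,g)=\int fg\,d\mu$. Regard $\phi$ and $\psi$ as $\mathcal H$-valued functions of $(x,t)$. Equation \eqref{glm} reads $(I+S)\psi=\phi$, where
$$
S(x,t)f=\int_x^\infty\big(\phi(y,t),f\big)\,\phi(y,t)\,dy .
$$
All moments of $|\mu|$ are finite, and $1/\sigma\le|k|^2$. By \eqref{bound}, $S$ is therefore smooth in trace norm on $\R\times[-2T,2T]$, and decays rapidly with its derivatives as $x\to+\infty$. Thus $D=D_j=\det(I+S)$ is smooth and has the second property.

The operator $S$ is symmetric for the bilinear form. If $\Lambda$ denotes multiplication by $k^2$, then
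\begin{equation}\label{comm}
S_xf=-(\phi,f)\phi,\qquad(\Lambda S-S\Lambda)f=(\phi_x,f)\phi-(\phi,f)\phi_x .
\end{equation}
Differentiating \eqref{glm} twice and using \eqref{comm} gives
$$
(I+S)(\psi_{xx}-\Lambda\psi)=\big(p+2(\phi,\psi)_x\big)\phi .
$$
The left side is $q\phi$, pointwise on $\Gamma$. Hence $q=p+2(\phi,\psi)_x$.

Wherever $D\ne0$, one has $D_x=-(\phi,\psi)D$. For $0\le t<T$, the coefficient $(\phi,\psi)$ is continuous on $\R$, and $D\to1$ at $+\infty$. So $D$ has no zeros, and $q=p-2\partial_x^2\log D$. The formula for $w$ follows by integrating $2w_x=q_0-q_1$ from $+\infty$.

\emph{Step 4: the order of the zeros.} Suppose that $D(\cdot,T)$ vanishes to infinite order at $a$. Choose linear maps $\alpha:\C^d\to\mathcal H$ and $\beta:\mathcal H\to\C^d$ such that $B=I+S+\alpha\beta$ is invertible near $a$. Then
$$
D=\det B\,\det(I_d-\beta B^{-1}\alpha).
$$
Pass to Taylor series in $x-a$. The last matrix has a nonzero formal null vector $c$, and $f=B^{-1}\alpha c$ is a nonzero formal solution of $(I+S)f=0$. Dividing by a power of $x-a$, we may assume that its constant term $f_0$ is nonzero.

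Let $\mathcal K$ be the space of all formal solutions, and let $f\in\mathcal K$. Since $f=-Sf$, its coefficients grow at most polynomially in $k$, so $\Lambda$ may be applied to them. Differentiation gives $(I+S)f_x=(\phi,f)\phi$. Pairing with $f$ and using symmetry yields $(\phi,f)^2=0$. Thus $(\phi,f)=0$ and $f_x\in\mathcal K$. It follows that $(\phi,f_x)=0$, and then $(\phi_x,f)=0$. By \eqref{comm}, $\Lambda f\in\mathcal K$.

All the vectors $\Lambda^if_0$ therefore lie in the finite-dimensional kernel of $I+S(a,T)$. So a nonzero polynomial in $k^2$ annihilates $f_0$. This is impossible, because $\mu$ has no atoms.

The sign of $t$ played no role, which gives the last assertion.
\end{proof}

\section{The nature of a collision of poles}\label{coll}

The analysis in this section is local near $(x,t)=(0,0)$, and $s$ denotes the real cube root of $t$.

\begin{theorem}\label{collision}
Let $v,D_0,D_1$ be smooth near the origin. Assume that, for $t<0$ and $D_0D_1\ne0$, the function $w$ solves \eqref{weq} and satisfies \eqref{rep}. Suppose that $D_0D_1(\cdot,0)$ has a zero of finite order at $0$. Then there are an integer $n\ne0$ and a number $w_1$ such that
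$$
w(x,0)=\frac nx+w_1x+O(x^2),
$$
and
\begin{equation}\label{poles}
w(x,t)=\sum_{\omega\in Z_n}\frac{\eps_\omega}{x-z_\omega(s)}+r(x,t).
\end{equation}
Here $r$ is smooth, and $\eps_\omega=1$ for the roots of $Q_n(y,1)$, while $\eps_\omega=-1$ for those of $Q_{n-1}(y,1)$. The functions $z_\omega$ are smooth in $s$, and
\begin{equation}\label{traj}
z_\omega(s)=\omega s-6(2n-\eps_\omega)w_1s^3+O(s^5).
\end{equation}
If $0\in Z_n$, the Taylor series of $z_0$ contains only powers of $s^3$.
\end{theorem}

To prove this, $q_0$ and $q_1$ are studied separately. A \emph{cluster of index} $m\ge1$ is a function
$$
q=-2\partial_x^2\log P+r
$$
which solves \eqref{kdv} for $t<0$ away from the zeros of $P$. Here $r$ is smooth, and $P$ is a monic polynomial in $x$ of degree $N=m(m+1)/2$, with coefficients smooth in $t$ and $P(x,0)=x^N$.

Taylor expansion of $P$ and $r$ turns a cluster into a power series in $t$ whose coefficients are Laurent series in $x$. This series solves \eqref{kdv}, as one sees by clearing denominators. It is therefore determined recursively by the Laurent series of $q(x,0)=2Nx^{-2}+O(1)$. The recursion shows that
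$$
q=\sum_{d\ge0}q^{[d]},\qquad q^{[d]}\text{ homogeneous of weight }d-2 .
$$
The part $q^{[0]}$ solves \eqref{kdv} with data $m(m+1)x^{-2}$, so $q^{[0]}=q^{(m)}$.

If $\pi_j(t)$ is the sum of the $j$th powers of the roots of $P$, the terms of $q$ with negative powers of $x$ are
\begin{equation}\label{sums}
2\sum_{j\ge0}(j+1)\pi_j(t)x^{-j-2}.
\end{equation}
Hence $s^{-j}\pi_j(s^3)$ is smooth in $s$, and its value at $0$ is the corresponding power sum for $Q_m(y,1)$. By Newton's identities, $s^{-N}P(sy,s^3)$ is smooth in $s$ and equals $Q_m(y,1)$ at $s=0$. The latter has simple roots. So the roots of $P$ are
$$
z_\omega=sy_\omega(s),\qquad y_\omega\text{ smooth},\quad y_\omega(0)=\omega,\quad Q_m(\omega,1)=0 .
$$

The next lemma shows how the roots respond to a change in the data. Let $V_{m,d}$ be the formal solution of
\begin{equation}\label{lin}
V_t-6(q^{(m)}V)_x+V_{xxx}=0,\qquad V(x,0)=x^{d-2}.
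\end{equation}
It is homogeneous of weight $d-2$ and has rational coefficients.

\begin{lemma}\label{compare}
Let $q,\tilde q$ be clusters of index $m$ with $\tilde q(x,0)-q(x,0)=cx^{d-2}+O(x^{d-1})$, where $c\ne0$ and $d\ge2$. Then $V_{m,d}(y,1)$ is the expansion at infinity of a rational function
$$
\sum_\omega\frac{4\ell_{m,d}(\omega)}{(y-\omega)^3}+\text{polynomial},
$$
and $\tilde z_\omega-z_\omega=c\,\ell_{m,d}(\omega)s^{d+1}+O(s^{d+2})$. If instead the two Laurent series coincide, $\tilde z_\omega-z_\omega$ vanishes to infinite order.
\end{lemma}

\begin{proof}
The recursion gives $\tilde q^{[e]}=q^{[e]}$ for $e<d$, and $\tilde q^{[d]}-q^{[d]}=cV_{m,d}$. On the other hand, $q^{[e]}(y,1)$ is the Taylor coefficient of $s^e$ in
$$
s^2q(sy,s^3)=\sum_\omega\frac2{(y-y_\omega(s))^2}+s^2r(sy,s^3).
$$
If $\tilde y_\omega-y_\omega=\beta_\omega s^e+O(s^{e+1})$ for all $\omega$, then $\tilde q^{[e]}-q^{[e]}$ has, at $t=1$, the polar part $\sum4\beta_\omega(y-\omega)^{-3}$. The assertions follow by induction on $e$.
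\end{proof}

\begin{proof}[Proof of Theorem \ref{collision}]
Let $N_j$ be the order of the zero of $D_j(\cdot,0)$, and put $n=N_1-N_0$. By \eqref{rep},
$$
w^2=v^2-\partial_x^2\log(D_0D_1).
$$
At $t=0$, the coefficients of $x^{-2}$ give $n^2=N_0+N_1$. Thus $n\ne0$, $N_1=n(n+1)/2$ and $N_0=n(n-1)/2$. The coefficients of $x^{-1}$ show that $w(x,0)$ has no constant term.

By the Malgrange preparation theorem \cite[Theorem 7.5.5]{Ho}, $D_j$ is a nonvanishing smooth function times a monic polynomial in $x$ of degree $N_j$, with smooth coefficients. So each $q_j$ is smooth or is a cluster, and \eqref{poles} follows.

Consider a cluster with $q(x,0)=2Nx^{-2}+c_0+c_1x+\cdots$. By \eqref{sums}, the coefficient of $x^{-2}$ in $q$ does not depend on $t$. Since $q_t=(3q^2-q_{xx})_x$, the coefficient of $x^{-1}$ in $q^2$ vanishes. At $t=0$ this says that $c_1=0$. Now compare $q$ with the exact solution $c_0+q^{(m)}(x+6c_0t,t)$. Their data differ by $O(x^2)$, so Lemma \ref{compare} gives
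$$
z_\omega=\omega s-6c_0s^3+O(s^5).
$$
Here $c_0=(2n-1)w_1$ for $q_1$, and $c_0=(2n+1)w_1$ for $q_0$. This is \eqref{traj}.

Finally, multiplying $s$ by a cube root of unity permutes the formal roots of $P(x,s^3)$. It fixes the only root which has no linear term.
\end{proof}

\section{Vertical movement of poles and the rate of blowup}

The size of the solution on the real line is governed by the imaginary parts of the poles. Some of the poles in \eqref{traj} are real to leading order, and this forces growth faster than the self-similar rate.

\begin{theorem}\label{main}
Let $u\in C([0,T);H^\infty)$ be a complex-valued solution of \eqref{mkdv} with maximal time of existence $T<\infty$, and let $w=-iu$.
\begin{enumerate}
\item There is a finite, nonempty set $X\subset\R$ such that $u$ extends smoothly to $t=T$ off $X$, and stays bounded in every $H^j$ outside any neighborhood of $X$.
\item At each $a\in X$, the function $w(\cdot,T)$ has an admissible pole, of some charge $n$. Near $(a,T)$, the function $w$ is given by \eqref{poles} and \eqref{traj}, in the variables $x-a$ and $s=(t-T)^{1/3}$.
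\item Either \eqref{rate} holds for some $\nu\in\mathcal N$ and $C>0$, or $(T-t)^\nu\|u(t)\|_\infty\to\infty$ for every $\nu$.
\item The exponent is $1$ if and only if $\Im w_1\ne0$ at every point of $X$. It can be $5/3$ only if some charge is divisible by $3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition \ref{det} to $w$, and also to $w(-x,-t)$, which is a solution on $(-T,0]$. It follows that, for some $L$, $w$ is bounded in every $H^j(\{|x|>L\})$ up to time $T$. Let $X$ be the zero set of $D_0D_1(\cdot,T)$. It is closed and discrete. By Theorem \ref{collision}, $w(\cdot,T)$ has a pole at each of its points, so $X\subset[-L,L]$ and $X$ is finite. If $X$ were empty, the $H^1$ norm would stay bounded and $T$ would not be maximal.

To prove admissibility, suppose that $n>0$; otherwise interchange the indices $0$ and $1$. Use the notation of Step 3 above, with $j=1$. The operator $D(I+S)^{-1}$ is an entire function of $S$. Hence, at $t=T$, the function $\psi=(I+S)^{-1}\phi$ has a Laurent series at $a$ with coefficients in $\mathcal H$. By continuity in $t$, this series solves $\psi_{xx}=(q_1+k^2)\psi$ for almost every $k$. Since $(\phi,\psi)=-D_x/D$ has a pole, $\psi$ has a pole for a set of $k$ of positive measure. Lemma \ref{DG} now shows that the pole of $w(\cdot,T)$ is admissible.

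For $t<T$, none of the $z_\omega$ is real, because $D_0D_1\ne0$. Their mutual distances are at least $c|s|$. For each real $x$, all terms of \eqref{poles} but one are therefore $O(1/|s|)$. Consequently,
\begin{equation}\label{norm}
\|u(t)\|_\infty=\frac1{\min|\Im z_\omega(s)|}+O\Big(\frac1{|s|}\Big),
\end{equation}
the minimum being taken over the poles at all points of $X$.

Each $\Im z_\omega$ is smooth in $s$. By \eqref{traj}, its order of vanishing is $1$ if $\omega$ is not real. If $\omega$ is real, the order is $3$ when $\Im w_1\ne0$, and at least $5$, possibly infinite, when $\Im w_1=0$. Every $Z_n$ contains a real number. So the largest of these orders is $3$, an integer at least $5$, or infinite, and \eqref{norm} gives the third assertion and the criterion for $\nu=1$. If $3\nmid n$, then $0\in Z_n$, and the order of $\Im z_0$ is infinite or a multiple of $3$. If moreover $\Im w_1=0$, this order is at least $6$. The statement about $5/3$ follows.
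\end{proof}

\section{Finite time blowup with prescribed profile or exponent}\label{constr}

The constructions use the Lax pair of \eqref{weq} in the form
\begin{equation}\label{akns}
\begin{aligned}
\psi_x&=w\psi+k\chi,&\qquad\psi_t&=B\psi+k(2q_0-4k^2)\chi,\\
\chi_x&=k\psi-w\chi,&\chi_t&=k(2q_1-4k^2)\psi-B\chi,
\end{aligned}
\end{equation}
where $B=2w^3-w_{xx}-4k^2w$. Here $\psi$ and $\chi$ solve \eqref{lax} for $q_0$ and $q_1$, respectively. The ratio $g=\chi/\psi$ satisfies
\begin{equation}\label{ric}
\begin{aligned}
g_x&=k(1-g^2)-2wg,\\
g_t&=k(2q_1-4k^2)-2Bg-k(2q_0-4k^2)g^2 .
\end{aligned}
\end{equation}

Recall the Darboux transformation \cite{Cr,MS}. If $g$ comes from a solution at $k=k_1$, then
\begin{equation}\label{darb}
\tilde w=w+\partial_x\log g=-w+k_1\frac{1-g^2}g
\end{equation}
again solves \eqref{weq}. The map
\begin{equation}\label{dmap}
(\psi,\chi)\mapsto(k\chi-k_1g\psi,\ k\psi-k_1\chi/g),
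\end{equation}
of determinant $k_1^2-k^2$, carries solutions of \eqref{akns} for $w$ to solutions for $\tilde w$. Start from $v$ and iterate, using solutions $(\psi_j,\chi_j)$ for $v$ with distinct nonzero $k_j^2$. By Crum's formula, the outcome is \eqref{rep} with the Wronskians
\begin{equation}\label{crum}
D_0={\rm Wr}(\psi_1,\dots,\psi_N),\qquad D_1={\rm Wr}(\chi_1,\dots,\chi_N).
\end{equation}
These are the products of the first, respectively second, components of the solutions used at the successive steps.

We also need the behavior at infinity. Let $k>0$, and let $w$ be bounded in $H^\infty$ near infinity on a compact time interval containing $0$. At $t=0$, the system in $x$ is asymptotic to one with eigenvalues $\pm k$. So at each end there is one decaying solution, up to a factor, and all other solutions have $g\to\pm1$ as $x\to\pm\infty$.

Suppose that $g(\cdot,0)$ tends to $1$ or $-1$ at a given end. The first equation in \eqref{ric} shows that $g^2-1$ lies in $H^\infty$ near that end. The second has the form $g_t=4k^3(g^2-1)$ plus a polynomial in $g$ with coefficients in $H^\infty$. By Gronwall's inequality, $g$ stays close to its limit for large $|x|$, and $g^2-1$ stays bounded in $L^2$ there. The first equation then bounds its derivatives. Thus $\tilde w$ is again bounded in $H^\infty$ near that end, and $\psi\chi\ne0$ there.

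\begin{theorem}\label{profile}
Let $X\subset\R$ be finite and nonempty. Let $f$ be smooth off $X$, belong to $H^\infty$ near infinity, and have an admissible pole at each point of $X$. There is a solution $w$ of the form \eqref{rep}, \eqref{crum}, defined for small $|t|$ and bounded in $H^\infty$ near infinity, such that $w(\cdot,0)=f$. The function $D_0D_1(\cdot,0)$ vanishes exactly on $X$, and to finite order.

If $\Im w_1\ne0$ at every point of $X$, then $u=iw$ belongs to $C([-\delta,0);H^\infty)$ for some $\delta>0$, and blows up at $t=0$ with final profile $if$.
\end{theorem}

\begin{proof}
Let $\mathcal M$ be the ring of functions which are smooth off $X$, and become smooth near each $a\in X$ after multiplication by a power of $x-a$. Fix $k>0$ and consider the system in $x$ from \eqref{akns}, with $w=f$.

Near a pole of charge $n>0$, Lemma \ref{DG} gives two independent Laurent solutions. They are the expansions of true solutions in $\mathcal M$: one sums them by Borel's lemma and removes the flat error by variation of parameters. All solutions except the multiples of one satisfy
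$$
\chi\sim c(x-a)^{-n},\qquad\psi\sim\frac{ck}{1-2n}(x-a)^{1-n},\qquad c\ne0 .
$$
For $n<0$ the roles of $\psi$ and $\chi$ are reversed. So the global solutions in $\mathcal M$ form a two-dimensional space.

In the corresponding complex projective line, the solutions for which $\psi\chi$ vanishes somewhere in $\R\setminus X$ lie on finitely many smooth curves, a null set. Choose a solution outside this set, with the above behavior at each pole, which decays at neither end. The transform $\tilde f$ given by \eqref{darb} is smooth off $X$ and lies in $H^\infty$ near infinity. Each charge has moved one unit towards $0$. By \eqref{dmap}, the system for $\tilde f$ has two independent solutions in $\mathcal M$ for all but finitely many values of the parameter. So its poles are admissible, by Lemma \ref{DG}. A direct calculation shows that $(1/\psi,-1/\chi)$ solves the system for $\tilde f$ with parameter $k$, and transforms $\tilde f$ back into $f$.

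Repeat this $N=\max|n|$ times, with distinct values of $k$. The result is a function $v_0\in H^\infty$ from which $f$ is recovered by $N$ Darboux transformations. Pull the solutions used in these transformations back to $v_0$, by inverting \eqref{dmap}. This gives solutions $(\psi_j,\chi_j)$ in $\mathcal M$ of a system with smooth coefficients, so they are smooth.

Let $v$ solve \eqref{weq} with data $v_0$, extend the $(\psi_j,\chi_j)$ in time by \eqref{akns}, and define $w$ by \eqref{rep} and \eqref{crum}. The product form of the Wronskians gives the assertion about their zeros. The remarks preceding the theorem, applied at each step, give the bound near infinity. The last statement follows from \eqref{traj}, since no pole is real for small $t\ne0$.
\end{proof}

To obtain the other exponents, we must know that certain coefficients in Lemma \ref{compare} do not vanish. They are real when $\omega$ is real.

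\begin{lemma}\label{nonzero}
Suppose that Lemma \ref{compare} applies with $(m,d)$ equal to $(1,5)$, $(2,4)$, $(3,4)$, or $(2,d)$ with $d\ge6$. Then $\ell_{m,d}(\omega)\ne0$ for every root $\omega$ of $Q_m(y,1)$.
\end{lemma}

\begin{proof}
For $m=1$ and $m=2$, the system \eqref{lax} with $q=q^{(m)}$ has the solutions
$$
\Psi=e^{kx-4k^3t}\Big(k-\frac1x\Big),\qquad
\Psi=e^{kx-4k^3t}\Big(k^2+\frac{3x(1-kx)}{x^3+12t}\Big),
$$
respectively. It follows from \eqref{lax} that $\partial_x(\Psi^2)$ solves the differential equation in \eqref{lin}. Its coefficient of $k^j$ is homogeneous, and is therefore a constant multiple of $V_{m,d}$, where $j=d+2m-1$. So it suffices to show that the coefficient of $k^j$ in $({\rm Res}_{x=\omega}\Psi)^2$ is nonzero at $t=1$.

For $m=1$ this square is $e^{-8k^3}$, and $j=6$, so the claim holds. For $m=2$ one has $\omega^3=-12$, and the square is $\omega^{-2}F(\omega k)$, where
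$$
F(\zeta)=(1-\zeta)^2\exp\Big(2\zeta+\frac23\zeta^3\Big)=\sum F_j\zeta^j .
$$
Let $e_j>0$ be the Taylor coefficients of the exponential factor, and put $b_j=e_{j-1}-e_j$. Then $F_j=b_{j-1}-b_j$. From $je_j=2e_{j-1}+2e_{j-3}$ one obtains
$$
jb_j=2b_{j-1}+2b_{j-3}+e_{j-1},\qquad jF_j=2F_{j-1}+2F_{j-3}+2b_{j-1}.
$$
Now $e_1=\dots=e_4=2$, so $b_2=b_3=b_4=0$ and $b_j>0$ for $j\ge5$. Next, $b_5=b_6=2/5$ and $b_7=b_8=2/7$. Thus $F_6=F_8=0$ and $F_7=4/35$, and $F_j>0$ for $j\ge9$ by induction. Since $j=d+3$, this covers $d=4$ and $d\ge6$.

For $m=3$, the polynomial $y^6+60y^3-720$ is irreducible over $\mathbb Q$, by Eisenstein's criterion at $5$. The rational function $V_{3,4}(y,1)$ has rational coefficients. If $\ell_{3,4}$ vanished at one root, it would therefore vanish at all of them. Then $V_{3,4}(y,1)$ would be a polynomial, and homogeneity would give $V_{3,4}=x^2$. This is not a solution of \eqref{lin}, since $x^2q^{(3)}$ depends on $x$.
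\end{proof}

By a \emph{multi-soliton} is meant a solution \eqref{rep}, \eqref{crum} with $v=0$ and
\begin{equation}\label{sol}
\psi_j=A_je^{\theta_j}+B_je^{-\theta_j},\quad\chi_j=A_je^{\theta_j}-B_je^{-\theta_j},\quad\theta_j=k_jx-4k_j^3t .
\end{equation}
The $k_j$ are distinct, $\Re k_j>0$, and $(A_j,B_j)\in\C^2\setminus\{0\}$. At each end of the real line, $D_0$ and $D_1$ are dominated by one and the same exponential. Hence $w$ and its derivatives decay exponentially, locally uniformly in $t$.

\begin{theorem}\label{allrates}
For every $\nu\in\mathcal N$ there is a multi-soliton $w$ such that $u=iw$ is smooth and exponentially decaying for $-\delta\le t<0$, and $\|u(t)\|_\infty\sim C|t|^{-\nu}$ as $t\uparrow0$, with $C>0$.
\end{theorem}

\begin{proof}
Take $X=\{0\}$ and let $f$ be given near $0$ by the following table, in which $d\ge6$. Each pole is admissible. The last two columns show the first two terms of $f^2\mp f'$, when these are singular.
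$$
\begin{array}{c|c|c|c}
\nu&f&q_1&q_0\\\hline
1&x^{-1}+ix&2x^{-2}+i&\text{smooth}\\[2pt]
5/3&3x^{-1}+ix^3&12x^{-2}+3ix^2&6x^{-2}+9ix^2\\[2pt]
2&x^{-1}+ix^4&2x^{-2}-2ix^3&\text{smooth}\\[2pt]
\dfrac{d+1}3&\dfrac2x-\dfrac{5ix^4}{1+ix^5}+ix^{d-1}&6x^{-2}+i(5-d)x^{d-2}&2x^{-2}-40ix^3
\end{array}
$$
For the last row, note that $f_*=-\partial_x\log(x^{-2}+ix^3)$ satisfies $f_*^2-f_*'=6x^{-2}$.

Let $w$ be the solution given by Theorem \ref{profile}. The first row is covered by \eqref{traj}. In the others, compare each cluster with $q^{(m)}$, using Lemmas \ref{compare} and \ref{nonzero}. If the second term in the table is $cx^{e-2}$, then $\Im c\ne0$, so $\Im z_\omega$ vanishes to order exactly $e+1$ for each real $\omega$. The orders are $5$ in the second row and $6$ in the third. In the last row they are $d+1$ for $q_1$ and $6$ for $q_0$. Thus $w$ is regular for small $t<0$, and \eqref{norm} gives the stated exponent.

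It remains to replace $w$ by a multi-soliton. First, any finite Taylor polynomial at $0$ is that of a multi-soliton at $t=0$, with arbitrarily large positive $k_j$. Indeed, for fixed distinct $k_j>0$, $A_j=1$ and small $B_j$,
$$
w(x,0)=\sum_j\gamma_jB_je^{-2k_jx}+O(|B|^2),\qquad\gamma_j=4k_j\prod_{i\ne j}\frac{k_i+k_j}{k_i-k_j}\ne0 .
$$
By the Vandermonde determinant and the inverse function theorem, all small Taylor polynomials of a given degree are attained, if enough $k_j$ are used. The scaling $w\mapsto\lambda w(\lambda x)$, with $\lambda$ large, gives the rest.

In the proof of Theorem \ref{profile}, replace $v_0$ by a multi-soliton which agrees with it to high order at $0$. Keep the parameters $k_j$ and the values $(\psi_j,\chi_j)(0,0)$. The Taylor coefficients of the Wronskians at $t=0$ are polynomials in these values and in those of $v_0$. So the outcome is a multi-soliton, with positive parameters, whose Laurent series at $t=0$ agrees with that of $f$ to any desired order.

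This multi-soliton may have other real singularities. To remove them, multiply all its parameters $k_j$ by $e^{i\alpha}$. This replaces $w(x,0)$ by $e^{i\alpha}w(e^{i\alpha}x,0)$. The entire function $D_0D_1(\cdot,0)$ has countably many zeros. So, for all but countably many $\alpha$, the origin is now its only real zero. For small $\alpha$, the second terms in the table keep their degrees and remain nonreal. The exponent is therefore unchanged.
\end{proof}

\section{Arbitrarily fast blowup}

The second alternative in Theorem \ref{main} also occurs, and the rate can be prescribed.

\begin{theorem}\label{fast}
Let $\lambda$ be a smooth real function near $0$, with $\lambda(0)=0$, and with $\lambda>0$ and $\lambda'\le0$ for $t<0$. There is a solution $u\in C([-\delta,0);H^\infty)$ of \eqref{mkdv} such that
$$
\lambda(t)\,\|u(t)\|_\infty\to1\qquad\text{as }t\uparrow0 .
$$
\end{theorem}

Since $\lambda$ may tend to zero as rapidly as desired, no upper bound holds for the rate of blowup. The proof applies one Darboux transformation to a small solution whose trace at $x=0$ is prescribed.

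\begin{lemma}\label{trace}
If $f\in C^\infty([-2,2])$ and $\eps=\|f\|_{H^1}$ is small enough, there is a solution $v\in C([-2,2];H^\infty)$ of \eqref{weq} with $\|v\|_\infty\le C\eps$ and $(v_x-v^2)(0,t)=f(t)$ for $|t|\le1$.
\end{lemma}

\begin{proof}
Define $E$ by $\widehat{Eh}(\xi)=-3i\xi\,\hat h(\xi^3)$. It is an isomorphism from $H^j$ onto $H^{3j}$, and $-\partial_x^3Eh=Eh'$. The solution of $V_t+V_{xxx}=0$ with data $Eh$ satisfies $V_x(0,t)=h(t)$.

For $h\in H^\infty$ with $\|h\|_{H^1}\le C\eps$, let $v$ solve \eqref{weq} with data $Eh$. Choose $\eta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
$$
\mathcal R(h)=\eta\,\big[(v_x-v^2)(0,\cdot)-h\big].
$$
It suffices to solve $h=\eta f-\mathcal R(h)$ in $H^\infty$.

Consider, for $|t|\le2$, a linear equation
$$
V_t+V_{xxx}=6(aV)_x+G,\qquad\|a\|_{L^2_xL^\infty_t}+\|a_x\|_\infty\le C\eps^2 .
$$
The $L^2_{x,t}$ norm of $(aV)_x$ is at most $C\eps^2$ times the left side of \eqref{kato}. Hence, for any $h_*\in L^2$,
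\begin{equation}\label{tr}
\|V_x(0,\cdot)-h_*\|_{L^2}+\eps\|V(0,\cdot)\|_{L^2}\le C\big(\eps\|h_*\|_{L^2}+\|V(\cdot,0)-Eh_*\|_{L^2}+\|G\|_{L^2_{x,t}}\big),
\end{equation}
the norms on the left being taken over $(-2,2)$. By \eqref{kpv}, this applies with $G=0$ to $V=v$, to $V=v_t$, and to the difference of two solutions. One finds
$$
\|\mathcal R(h)\|_{H^1}\le C\eps\|h\|_{H^1},\qquad\|\mathcal R(h)-\mathcal R(\tilde h)\|_{L^2}\le C\eps\|h-\tilde h\|_{L^2}.
$$
The iterates $h_0=0$, $h_{i+1}=\eta f-\mathcal R(h_i)$ therefore stay in a ball of radius $C\eps$ in $H^1$, and converge in $L^2$.

For $j\ge2$, apply \eqref{tr} with $V=\partial_t^jv$, $a=v^2$ and $h_*=h^{(j)}$. The constant in \eqref{tr} does not depend on $j$. The remaining terms are $G$, $V(\cdot,0)-Eh_*$, the trace of $\partial_t^j(v^2)-2vV$, and the terms in which $\eta$ is differentiated. Estimate traces by the $H^1_x$ norm, and use \eqref{weq} to eliminate time derivatives. Apart from derivatives of $h$ of order less than $j$, what must be bounded in $L^2_x$ are monomials in the $x$-derivatives of $v$. The linear ones have order at most $3j-1$. The others have total order at most $3j+1$, with one factor of order at most $3j-2$ and the rest of order at most $3j-3$.

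Put the second highest factor in $L^2$ and the others in $L^\infty$. Each term is then at most $K_j(1+\|v\|_{L^\infty_tH^{3j-1}})$, where $K_j$ depends only on $j$ and a bound for $\|h\|_{H^{j-1}}$. Use \eqref{kpv} and interpolation, and take $\|h\|_{H^j}=\|h\|_{L^2}+\|h^{(j)}\|_{L^2}$. This gives
$$
\|\mathcal R(h)\|_{H^j}\le C\eps\|h\|_{H^j}+K_j\big(1+\|h\|_{H^j}^{2/3}\big),
$$
with $C$ independent of $j$. By induction on $j$, the iterates are bounded in every $H^j$. Their limit is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fast}]
For small $k>0$, Lemma \ref{trace} provides a solution $v$ with $\|v\|_\infty\le Ck^2<k$ and
$$
p_1(0,t)=2k^2+\tfrac i2k^2\lambda'(k^3t),\qquad|t|\le1 .
$$
Let $(\psi,\chi)$ solve \eqref{akns} for $v$, with the value $(1,0)$ at the origin. Let $w$ be the corresponding Darboux transform of $v$. At $t=0$,
$$
\partial_x\Re(\bar\psi\chi)\ge(k-|v|)\big(|\psi|^2+|\chi|^2\big)>0 .
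$$
So $\psi\chi$ vanishes only at $x=0$, and the solution decays at neither end. For small $|t|$, it follows that $w$ is bounded in $H^\infty$ away from $x=0$.

On $x=0$, the second equation in \eqref{ric} reads $g_t=ik^3\lambda'(k^3t)+b(t)g$, with $b$ bounded near $t=0$. Since $\lambda'$ has one sign, $g(0,t)=i\lambda(k^3t)(1+o(1))$ as $t\uparrow0$. The first equation gives $g_x=k+o(1)$ near the origin. Hence
$$
g(x,t)=\big(kx+i\lambda(k^3t)\big)\big(1+o(1)\big)\qquad\text{as }(x,t)\to(0,0),\ t<0 .
$$
By \eqref{darb}, $w$ is regular for small $t<0$, and $\|w(t)\|_\infty\sim k/\lambda(k^3t)$. The solution $u=ik^{-1}w(x/k,t/k^3)$ has the required property.
\end{proof}

\begin{remark}\label{rough}
For $j\ge1$ and $f\in H^j$, the same estimates give $v\in C([-2,2];H^{3j})$, by approximation. One may then take $\lambda(t)=\max(-t,0)^\nu$ with any real $\nu>j+1$. So every sufficiently large real exponent occurs in $H^{3j}$, and the third assertion of Theorem \ref{main} is false in every Sobolev space of finite order.
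\end{remark}

\section{Some explicit examples}

Theorem \ref{collision} applies on any horizontal line in the complex $x$-plane. It therefore describes every collision of poles of every multi-soliton. The number of colliding poles is always a square. For $|n|=2$, the relevant polynomials are $x^3+12t$ and $x$, which accounts for the two laws in \cite[Theorem 5.1]{BVW}.

Every square occurs, even for real solutions. In \eqref{sol}, take $\psi_j=\cosh\theta_j$, $\chi_j=\sinh\theta_j$ and $k_j=(j-\frac12)\kappa$ for $1\le j\le N$. At $t=0$, the functions $\psi_j/\cosh(\kappa x/2)$ and $\chi_j/\sinh(\kappa x/2)$ are polynomials of degree $j-1$ in $\cosh\kappa x$. Hence $D_0D_1(x,0)$ is a constant multiple of $(\sinh\kappa x)^{N^2}$, and
$$
w(x,0)=\frac{N\kappa}{\sinh\kappa x}=\frac Nx-\frac{N\kappa^2}6x+\cdots .
$$
For $\kappa=1$, the function $iw(x+i\pi/2,t)$ is the real $N$-soliton solution with data $N\sech x$. Thus $N^2$ of its poles meet at $x=-i\pi/2$ when $t=0$. For $\kappa=e^{i\alpha}$ with $0<\alpha<\pi/2$, the coefficient $w_1$ is not real. Then $u=iw$ is an explicit, exponentially decaying solution which blows up at a single point, with charge $N$ and exponent $1$.

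Two finer questions are not settled here. The first is which exponents go with a given charge. In general this requires knowing when the numbers $\ell_{m,d}(\omega)$ vanish, and Lemma \ref{nonzero} treats only the cases needed above. The second is the exact set of rates for data of finite regularity.

\end{document}
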